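\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}{Question}
\newtheorem*{thm*}{Theorem}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\Leb}{\mathsf{Leb}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\interior}{Int}

\title{Non-ergodic Minimal Actions on the Circle below $C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Conjectures of Ghys, Sullivan and Hector predict that a minimal finitely generated
group of $C^2$ circle diffeomorphisms is ergodic, and that an exceptional minimal set
has measure zero and finitely many orbits of gaps. We show that for every $\alpha<1$
the $C^{1+\alpha}$ versions of all three statements fail for groups with no invariant
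measure. In fact, the boundary action of any closed hyperbolic surface group is
topologically conjugate to a $C^{1+\alpha}$ action with a measurable fundamental domain.
We also show that the first two statements fail for every modulus of continuity of the
derivative that is weaker than Lipschitz.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finitely generated group of orientation-preserving diffeomorphisms of the
circle $\T=\R/\Z$. If $G$ has no finite orbit, then either all orbits are dense, and $G$
is called \emph{minimal}, or all orbits accumulate on an invariant Cantor set, the
\emph{exceptional minimal set}. The components of the complement of this set are its
\emph{gaps}. The group is \emph{ergodic} if every invariant Borel set has Lebesgue
measure 0 or 1. Three conjectures going back to Ghys, Sullivan and Hector (see
\cite{DKN2,DKN3,Navas}) say that when $G$ consists of $C^2$ diffeomorphisms,
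\begin{itemize}
\item[(A)] if $G$ is minimal, then it is ergodic;
\item[(B)] an exceptional minimal set has Lebesgue measure zero;
\item[(C)] an exceptional minimal set has finitely many orbits of gaps.
\end{itemize}
For cyclic groups (A) was proved by Katok and by Herman \cite{Herman,KH}. Deroin,
Kleptsyn and Navas \cite{DKN2} proved (A) and (B) under a hypothesis on the
non-expandable points of the action. For real-analytic actions, (B) and (C) were
established in \cite{DKN3}, and (A) is known for large classes of groups
\cite{DKN3,Alvarez}.

It is classical that some smoothness is needed. Denjoy's examples, which can be made
$C^{1+\alpha}$ for every $\alpha<1$ \cite{Herman}, violate (B) and (C). Oliveira and
da Rocha \cite{OR} found minimal non-ergodic $C^1$ diffeomorphisms, and Kodama and
Matsumoto \cite{KM} found minimal $C^1$ diffeomorphisms with a measurable fundamental
domain. All of these are semi-conjugate to rotations.

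The substance of the conjectures, however, lies in the groups that preserve no
probability measure, and such groups tolerate a loss of regularity much better. For
instance, they have elements with hyperbolic fixed points already in class $C^1$
\cite{DKN1}. The basic criterion for ergodicity, which comes from Sullivan's expansion
argument and work of Hurder, needs only a H\"older derivative.

\begin{thm*}{\cite{DKN2}}
Let $G$ be a minimal finitely generated group of $C^{1+\alpha}$ circle diffeomorphisms,
and let $G_n$ be the ball of radius $n$ in a word metric. If
$\limsup_n\frac1n\max_{g\in G_n}\log g'(x)>0$ for almost every $x$, then $G$ is ergodic.
\end{thm*}

Counterexamples to (A) and (B) without an invariant measure can be built in class $C^1$
from the non-ergodic expanding maps of Quas \cite{Quas} and the fat horseshoe of Bowen
\cite{Bowen}; the role of regularity is discussed in \cite{DKN2}. These constructions are
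uniformly expanding, so bounded distortion rules them out as soon as the derivative is
H\"older. To our knowledge, the range between $C^1$ and $C^2$ has remained open.

\begin{question}\label{q:main}
Do {\rm (A)}, {\rm (B)} and {\rm (C)} hold for finitely generated groups of
$C^{1+\alpha}$ diffeomorphisms with no invariant probability measure, at least when
$\alpha$ is close to $1$?
\end{question}

We answer this in the negative, using actions that are completely rigid in high
regularity. Let $\Gamma$ be a torsion-free cocompact lattice in $\mathrm{PSL}_2(\R)$,
acting on the boundary $\partial\HH$ of the hyperbolic plane. We call an action $\rho$ of
$\Gamma$ on $\T$ \emph{semi-conjugate} to the boundary action if
$\pi\circ\rho(\gamma)=\gamma\circ\pi$ for all $\gamma\in\Gamma$, where
$\pi\colon\T\to\partial\HH$ is continuous, monotone and of degree one. Such an action has
maximal Euler number and no invariant probability measure. Ghys proved that if it is $C^2$
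then it is minimal \cite{Ghys1}, and that if it is $C^3$ then it is differentiably
conjugate to a projective action \cite{Ghys2}. Below $C^2$ we find that there is a great
deal of freedom.

\begin{thm}\label{thm:main}
Let $\Gamma$ be as above and let $0<\alpha<1$. There is a Cantor set
$Z\subset\partial\HH$, whose translates $\gamma Z$, $\gamma\in\Gamma$, are pairwise
disjoint, with the following property. For every Borel probability measure $\mu$ on $Z$
there is an action $\rho$ of $\Gamma$ on $\T$ by $C^{1+\alpha}$ diffeomorphisms such that
\begin{itemize}
\item $\rho$ is semi-conjugate to the boundary action by a map $\pi$;
\item $\Leb\big(\pi^{-1}(\Gamma E)\big)=\mu(E)$ for every Borel set $E\subset Z$.
\end{itemize}
\end{thm}

Taking $\mu$ first without atoms and then with atoms, we settle Question~\ref{q:main}.

\begin{thm}\label{thm:counter}
For every $\alpha<1$ the group $\Gamma$ has the following two actions by $C^{1+\alpha}$
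diffeomorphisms of the circle.
\begin{enumerate}
\item An action topologically conjugate to the boundary action, and hence minimal, for
which the translates of some Cantor set are pairwise disjoint and cover almost all of the
circle. In particular, this action is not ergodic.
\item An action semi-conjugate to the boundary action, with an exceptional minimal set of
positive measure which has infinitely many orbits of gaps. Every gap has trivial
stabilizer.
\end{enumerate}
\end{thm}

The second action shows that Ghys's minimality theorem fails in every class
$C^{1+\alpha}$, $\alpha<1$. So does Duminy's theorem \cite{CC}, according to which a leaf
bordering an exceptional minimal set of a $C^2$ foliation has a Cantor set of ends: in the
suspension of this action all such leaves are planes.

If we are free to choose the group, then we can come much closer to $C^2$. By a modulus we
mean a concave homeomorphism $\omega$ of $[0,\infty)$, and we say that $g$ is
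$C^{1+\omega}$ if $|g'(x)-g'(y)|\le C\omega(|x-y|)$ for some $C$.

\begin{thm}\label{thm:modulus}
Let $\omega$ be a modulus with $\omega(t)/t\to\infty$ as $t\to0$. Each of {\rm (A)} and
{\rm (B)} fails for a group with no invariant probability measure, generated by the
rotation $x\mapsto x+\frac12$ and one $C^{1+\omega}$ diffeomorphism. This diffeomorphism is
twice differentiable everywhere and is $C^\infty$ away from a single point.
\end{thm}

The only moduli excluded from Theorem~\ref{thm:modulus} are those comparable to $t$ near
$0$. Thus a Lipschitz derivative is the weakest hypothesis of this kind under which (A) or
(B) could hold. We do not decide the $C^2$ conjectures themselves. We also do not know
whether the actions in Theorem~\ref{thm:counter} can be chosen independently of $\alpha$.

To prove Theorem~\ref{thm:main} we use the distribution function of a measure with
prescribed Radon--Nikodym derivatives as a new coordinate. This way of producing smooth
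structures is due to Cawley \cite{Cawley} for Anosov maps of the torus. Kucherenko and Quas
\cite{KQ} give an explicit version, in which H\"older regularity comes from lower bounds on
the measures of intervals, and Fenley, Mann and Potrie \cite{FMP}, following Tholozan, apply
the method to circle actions. In these works the derivatives are H\"older in the original
coordinate and the resulting systems are uniformly hyperbolic. Ours are H\"older only in the
new coordinate. We first make one closed geodesic neutral, in the manner of Hofbauer's
potentials \cite{Hofbauer} and the convergent groups of Dal'bo, Otal and Peign\'e
\cite{DOP}. During a long passage along this geodesic a large distortion can be built up in
small steps, as in the counterexamples to Kopell's lemma of Pixton \cite{Pixton} and Tsuboi
\cite{Tsuboi}. We use this distortion to steer the measure into a still longer passage.

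\section{Preliminary Results}

\subsection{Densities and Change of Coordinates}

We work in the upper half-plane $\HH$ with base point $o=i$, and denote by
$b_\xi(p,q)=\lim_{z\to\xi}\big(d(p,z)-d(q,z)\big)$ the Busemann function. A \emph{cocycle}
is a continuous real function $c_\xi(p,q)$ of $\xi\in\partial\HH$ and $p,q\in\HH$ such that
$$
c_\xi(p,q)+c_\xi(q,q')=c_\xi(p,q'),\qquad
c_{\gamma\xi}(\gamma p,\gamma q)=c_\xi(p,q)\quad(\gamma\in\Gamma).
$$
A \emph{density} for $c$ is a family $(\nu_p)_{p\in\HH}$ of non-zero finite measures on
$\partial\HH$ such that
$$
\gamma_*\nu_p=\nu_{\gamma p},\qquad \frac{d\nu_p}{d\nu_q}(\xi)=e^{c_\xi(p,q)}.
$$
Atoms are allowed. The common support of these measures is $\Gamma$-invariant, so it is all
of $\partial\HH$.

\begin{lem}\label{lem:coordinates}
Let $(\nu_p)$ be a density for $c$ such that $\nu_o$ is a probability measure. Suppose that
there is a constant $C$ such that
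\begin{equation}\label{eq:holder}
|c_\xi(p,q)-c_{\xi'}(p,q)|\le C\,\nu_p(J)^\alpha
\end{equation}
whenever $d(p,q)\le1$ and $J$ is an open arc with endpoints $\xi,\xi'$. Then there is a
$C^{1+\alpha}$ action of $\Gamma$ on $\T$ which is semi-conjugate to the boundary action by
a map $\pi$ with $\pi_*\Leb=\nu_o$.
\end{lem}

\begin{proof}
The distribution function of $\nu_o$ is strictly increasing. Its generalized inverse is a
continuous monotone map $\pi\colon\T\to\partial\HH$ of degree one with $\pi_*\Leb=\nu_o$,
and the fibre $\pi^{-1}(\xi)$ is a closed interval of length $\nu_o\{\xi\}$. For
$\gamma\in\Gamma$ put $D_\gamma(\xi)=\exp c_\xi(\gamma^{-1}o,o)$, so that
$\nu_o(\gamma E)=\int_ED_\gamma\,d\nu_o$. In particular $\gamma$ permutes the atoms. Hence
there is a unique orientation-preserving homeomorphism $\rho(\gamma)$ which maps each fibre
$\pi^{-1}(\xi)$ affinely onto $\pi^{-1}(\gamma\xi)$. By uniqueness, $\rho$ is an action.

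The length of $\rho(\gamma)[x,y]$ is $\int_x^yD_\gamma\circ\pi$. Therefore $\rho(\gamma)$ is
a $C^1$ diffeomorphism with derivative $D_\gamma\circ\pi$. Now join $o$ to $\gamma^{-1}o$ by
steps of length at most one and add the inequalities \eqref{eq:holder}. This gives
$|D_\gamma(\xi)-D_\gamma(\xi')|\le C_\gamma\nu_o(J)^\alpha$. The open arc from $\pi(x)$ to
$\pi(y)$ has $\nu_o$-measure at most the length of $[x,y]$, so $D_\gamma\circ\pi$ is
$\alpha$-H\"older.
\end{proof}

\subsection{Rays and Axes}\label{sec:axes}

Conjugating $\Gamma$, we assume that the stabilizer of the imaginary axis $A_0$ is generated
by $f(z)=e^{-L}z$ with $L>0$. Fix $h\in\Gamma\setminus\langle f\rangle$. Then
$h(0)\ne0,\infty$, and after a further conjugation by a dilation we have $|h(0)|=1$. Set
$$
\tau(z)=-L^{-1}\log|z|\in[-\infty,\infty],\qquad z\in\HH\cup\partial\HH,
$$
so that $\tau\circ f=\tau+1$. Let $\cA=\{gA_0:g\in\Gamma\}$. We call its elements
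\emph{axes}, and write $\pr_A$ for the orthogonal projection onto $A$. For $A=gA_0$ the
quantity
$$
t_A(p,\xi)=\tau(g^{-1}\xi)-\tau(g^{-1}p)
$$
does not depend on the choice of $g$. It is the signed distance from $\pr_Ap$ to $\pr_A\xi$,
in units of $L$. We use the following standard facts, in which $z(s)$ is the unit speed ray
from $p$ to $\xi$, and $C_0$ depends only on $\Gamma$ and $f$.

\begin{itemize}
\item[(G1)] The gradient of $p\mapsto\tau(g^{-1}p)$ has norm $1/(L\cosh d(p,A))$, and
$\tau(g^{-1}z(s))$ is monotone in $s$.
\item[(G2)] Suppose that $t=t_A(p,\xi)\ge1$, and let $d=d(p,A)$. For $0\le s\le Lt$, the
point $z(d+s)$ is within $C_0$ of the point of $A$ at distance $s$ from $\pr_Ap$ in the
direction of $\pr_A\xi$. We call $[d,d+Lt]$ the \emph{stretch} of $A$ along the ray.
\item[(G3)] A unit ball meets at most $C_0$ axes. The stretches of two distinct axes along
a ray overlap in length at most $C_0$.
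\end{itemize}

Here (G1) is a direct computation, together with the fact that the level sets of $\tau$ are
geodesics. For (G2), the broken geodesic through $p$, $\pr_Ap$, $\pr_A\xi$, $\xi$ has right
angles and a middle side of length at least $L$, so it is distance-minimizing up to an
additive constant. Property (G3) follows from discreteness and cocompactness. From (G2) and
(G3) we obtain
\begin{equation}\label{eq:count}
\sup_{p,\xi,j}\ \#\{A\in\cA:\ t_A(p,\xi)\ge1,\ j\le d(p,A)\le j+1\}<\infty .
\end{equation}

We also need to record how long a ray follows a certain second axis after it leaves $A$. For
$\xi\in\R\setminus\{0\}$ define the $f$-invariant function
$$
u(\xi)=\sup_{m\in\Z}\tau(h^{-1}f^{-m}\xi)\in(-\infty,\infty],
$$
and for $A=gA_0$ let $u_A(\xi)=u(g^{-1}\xi)$. Fix a closed interval $I$ about $h(0)$ on which
$|\tau|\le\frac14$. The intervals $f^mI$ are disjoint. Hence, when $u_A(\xi)$ is large, the
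supremum is attained at a single $m$, namely the one with $g^{-1}\xi\in f^mI$. In this case
we define the \emph{successor} of $A$, relative to $\xi$, to be
$A^\sharp=gf^mhA_0\neq A$. Since $\pr_A\xi$ is at bounded distance from $gf^mho$,
\begin{equation}\label{eq:successor}
d(\pr_A\xi,A^\sharp)=O(1),\qquad t_{A^\sharp}(\pr_A\xi,\xi)=u_A(\xi)+O(1).
\end{equation}
If $A^\sharp=g'A_0$, then $A=g'f^{-j}h^{-1}A_0$ and $u_A(\xi)=\tau(g'^{-1}\xi)+j$ for some
$j\in\Z$. This gives one more property, for points $\xi$ which are not endpoints of axes.

\begin{itemize}
\item[(G4)] If two distinct axes have the same successor, then their values of $u_A(\xi)$
differ by a non-zero integer.
\end{itemize}

\section{Smooth realization}

The purpose of this section is to construct a cocycle which has many densities, all of them
satisfying the hypothesis of Lemma~\ref{lem:coordinates}.

\begin{thm}\label{thm:cocycle}
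For each $\alpha\in(0,1)$ there exist a cocycle $c$ and a Cantor set $Z\subset\partial\HH$
with pairwise disjoint translates such that
\begin{itemize}
\item $P(\xi):=\sum_{\gamma\in\Gamma}e^{c_\xi(\gamma o,o)}<\infty$ for every $\xi\in Z$;
\item every density for $c$ satisfies \eqref{eq:holder}.
\end{itemize}
\end{thm}

The proof occupies the next three subsections. Fix $\eps\in(0,1)$ with
$\alpha(1+5\eps)<1$, and put $\delta=1+\eps$. The construction depends on a large integer
$N$. Until $N$ is fixed in Lemma~\ref{lem:chains}, the constants implied by $\lesssim$,
$\asymp$ and $O(\cdot)$ do not depend on it.

\subsection{Definition of the cocycle}

Let $\chi(x)=\min(1,\max(0,x))$. Choose a smooth function $\theta\colon\R\to[0,1]$ which is
supported in $(\frac12,2)$ and equals 1 on $[\frac34,\frac54]$. For $k\ge1$ and $l\ge2$ define
\begin{gather*}
n_k=(4N)^k,\qquad \Theta_k(t)=6(\log n_k)\,\theta(t/n_k),\\
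\beta_l(u)=\log^+\frac{n_l}{2+2|u-n_l|}+\eps(\log n_l)\,\chi\big(2-4|u-n_l|\big).
\end{gather*}
The function $\beta_l$ vanishes unless $|u-n_l|<n_l/2$, so the $\beta_l$ have disjoint
supports. We have $e^{\beta_l}\le n_l^\delta$ everywhere, and $e^{\beta_l}\ge n_l^\delta/3$
where $|u-n_l|\le\frac14$. We view the positive integers as a binary tree, in which the
parent of $l$ is $l^*=\lfloor l/2\rfloor$. Note that $n_l\le n_{l^*}^3$, and hence
$\beta_l\le6\log n_{l^*}$. Now let
$$
V(t,u)=\delta\int_N^t\chi(s-N)\Big(L-\frac1s\Big)ds
+\sum_{l\ge2}\int_0^{\Theta_{l^*}(t)}\chi\big(\beta_l(u)-s\big)\,ds
$$
for $t\ge N$, and $V(t,u)=0$ for $t\le N$. For $t\ge N$ its derivative $\phi=\partial_tV$ is
\begin{equation}\label{eq:phi}
\phi(t,u)=\delta\chi(t-N)\Big(L-\frac1t\Big)
+\sum_{l\ge2}\Theta_{l^*}'(t)\,\chi\big(\beta_l(u)-\Theta_{l^*}(t)\big).
\end{equation}
At most one term of the sum is non-zero, and this requires $t>2N$. Also
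$|\Theta_k'|\lesssim(\log n_k)/n_k$. So for large $N$ we have $0\le\phi\le3L$, and
$\phi(t,u)\to\delta L$ as $t\to\infty$, uniformly in $u$.

Put $B(t,u)=\exp\min\big(\Theta_{l^*}(t),\beta_l(u)\big)$ if $\beta_l(u)>0$ for some $l$, and
$B(t,u)=1$ otherwise. The sum in the definition of $V$ is within 1 of $\log B(t,u)$.
Therefore, with $\eta=N^\delta e^{-\delta LN}$,
\begin{equation}\label{eq:weight}
e^{V(t,u)-\delta Lt}\asymp\eta\,t^{-\delta}B(t,u)\qquad\text{for }t\ge N-O(1).
\end{equation}
Observe that $\eta\to0$ as $N\to\infty$.

The function $\Phi_a(\xi)=\phi(\tau(\xi)-a,u(\xi))$ extends continuously to all
$(a,\xi)\in\R\times\partial\HH$, with $\Phi_a(0)=\delta L$ and $\Phi_a(\infty)=0$. It
satisfies $\Phi_{a+1}\circ f=\Phi_a$. We define
\begin{equation}\label{eq:cocycle}
c_\xi(p,q)=-\delta\,b_\xi(p,q)
+\sum_{A=gA_0\in\cA}\ \int_{\tau(g^{-1}p)}^{\tau(g^{-1}q)}\Phi_a(g^{-1}\xi)\,da .
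\end{equation}
The term of $A$ does not depend on the choice of $g$. If $\xi$ is not an endpoint of $A$, this
term equals
$$
V\big(t_A(p,\xi),u_A(\xi)\big)-V\big(t_A(q,\xi),u_A(\xi)\big).
$$
When $d(p,q)\le1$ it is $O(e^{-d(p,A)})$ by (G1), and it vanishes unless $t_A(p,\xi)\ge1$. By
\eqref{eq:count} the series converges locally uniformly. Thus $c$ is a cocycle, and
\begin{equation}\label{eq:lip}
|c_\xi(p,q)|\lesssim1+d(p,q).
\end{equation}
We use \eqref{eq:lip} without further comment to move base points by bounded distances.

\begin{lem}\label{lem:lower}
If $q$ lies on the ray from $p$ to $\xi$, then $c_\xi(p,q)\ge-\delta d(p,q)$. If
$t=t_A(p,\xi)$ satisfies $N\le t<\infty$, then
$$
e^{c_\xi(p,\pr_A\xi)}\gtrsim\eta\,e^{-\delta d(p,A)}\,t^{-\delta}B(t,u_A(\xi)).
$$
\end{lem}

\begin{proof}
For $q$ on the ray, every term of the series in \eqref{eq:cocycle} is non-negative, by the
monotonicity in (G1) and because $\phi\ge0$. This proves the first claim. For the second, take
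$q$ at the end of the stretch of $A$, so that $d(q,\pr_A\xi)\le C_0$ and $t_A(q,\xi)\le N$.
Keep only the term of $A$, and apply \eqref{eq:weight}.
\end{proof}

\subsection{Convergence of the Poincar\'e series}

Let $\xi$ be a point which is not an endpoint of any axis. We abbreviate $e_A=\pr_A\xi$,
$u_A=u_A(\xi)$ and $t_A(q)=t_A(q,\xi)$. We say that $A$ has \emph{type $l$} if
$\beta_l(u_A)>0$, and that $A$ is \emph{plain} if it has no type. We write $A\to A'$ if either
$A$ is plain, or $A$ has a type and $A'=A^\sharp$. For a constant $C_1$ let
$$
K(q,A)=C_1\eta\,e^{-\delta d(q,A)}\,t_A(q)^{-\delta}B(t_A(q),u_A)
$$
if $t_A(q)\ge1$, and $K(q,A)=0$ otherwise. A \emph{chain} is a sequence $(p,A_1,\dots,A_r)$
with $p\in\Gamma o$, $r\ge1$ and $A_1\to\dots\to A_r$. Its \emph{weight} is
$$
K(p,A_1)K(e_{A_1},A_2)\cdots K(e_{A_{r-1}},A_r).
$$

\begin{lem}\label{lem:upper}
The constant $C_1$ can be chosen independently of $N$ so that the following holds. Let
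$p\in\Gamma o$, and let $A_1,A_2,\dots$ be the axes with $t_A(p)>N$, in the order of their
stretches along the ray from $p$ to $\xi$. Then each $(p,A_1,\dots,A_r)$ is a chain, and its
weight is at least $\exp c_\xi(p,e_{A_r})$.
\end{lem}

\begin{proof}
Let $z(s)$ be the ray, and let $[s_i,s_i']$ be the stretch of $A_i$. Then $s_i'-s_i>LN$ and,
by (G3), $s_{i+1}\ge s_i'-C_0$. Put $e_0=p$, $s_0'=0$ and $e_i=e_{A_i}$. By (G2), $e_i$ is
within $C_0$ of $z(s_i')$.

Suppose that $A_i$ has a type, so that $u_{A_i}\ge8N^2$. By \eqref{eq:successor} and (G1), the
axis $A_i^\sharp$ is in our list. Its stretch begins before $s_i'+O(1)$ and ends at
$s_i'+Lu_{A_i}+O(1)$. There is no room for a stretch of length $LN$ between those of $A_i$ and
$A_i^\sharp$, so $A_{i+1}=A_i^\sharp$. Thus we have a chain.

Since $d(z(s),A_i)\ge s_i-s$, integrating (G1) gives
\begin{equation}\label{eq:early}
|t_{A_i}(p)-t_{A_i}(z(s))|\lesssim e^{s-s_i}.
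\end{equation}
Consider the series for $c_\xi(p,z(s_r'))$. Axes outside our list contribute nothing. By
\eqref{eq:early}, the $A_i$ with $i>r$ contribute $O(1)$ in total. As $V\ge0$, it follows that
$$
c_\xi(p,e_r)\le O(1)+\sum_{i=1}^r
\Big(V\big(t_{A_i}(p),u_{A_i}\big)-\delta(s_i'-s_{i-1}')\Big).
$$
Let $t_i=t_{A_i}(e_{i-1})$. Applying \eqref{eq:early} with $s=s_{i-1}'$, we get
$t_i=t_{A_i}(p)+O(1)$. Moreover $d(e_{i-1},A_i)\le s_i-s_{i-1}'+O(1)$. Since $V$ is
$3L$-Lipschitz in $t$, the $i$th summand is at most
$$
V(t_i,u_{A_i})-\delta Lt_i-\delta d(e_{i-1},A_i)+O(1).
$$
The lemma now follows from \eqref{eq:weight}.
\end{proof}

For $A$ of type $l$ put $H(A)=e^{\beta_l(u_A)}$ and $Q(A)=1+l^{-2}H(A)$, and call $A$
\emph{central} if $|u_A-n_l|<\frac12$. For plain $A$ put $H(A)=0$ and $Q(A)=1$.

\begin{lem}\label{lem:chains}
If $N$ is sufficiently large, independently of $\xi$, then the chains ending at an axis $A'$
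have total weight at most $Q(A')$. Suppose further that $A'$ has type $l$, and let $k=l^*$. The
chains ending at $A'$ which do not arrive there from a central axis of type $k$ have total
weight
$$
\lesssim 1+H(A')\,n_k^{-\eps}\log n_k .
$$
\end{lem}

\begin{proof}
We estimate the quantity
$$
T(A')=\sum_{p\in\Gamma o}K(p,A')+\sum_{A\to A'}Q(A)K(e_A,A').
$$
Let $k=l^*$ if $A'$ has type $l$, and let $k=1$ if $A'$ is plain. In either case
$B(t,u_{A'})\le1+H(A')$ for all $t$, and $B(t,u_{A'})=1$ unless $n_k/2<t<2n_k$.

Each of the families $\Gamma o$ and $(e_A)_{A\in\cA}$ has boundedly many members in a unit ball,
the second by (G3). By comparing areas, we see that $O(e^j)$ members $q$ satisfy
$d(q,A')\in[j,j+1]$ and $t_{A'}(q)\in[m,m+1]$. Summing over $j\ge0$ and $m\ge1$, and using
$\delta>1$, we obtain
\begin{equation}\label{eq:generic}
\sum_{p\in\Gamma o}K(p,A')+\sum_{A\in\cA}K(e_A,A')\lesssim\eta\big(1+n_k^{-\eps}H(A')\big).
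\end{equation}

It remains to bound the sum of $(Q(A)-1)K(e_A,A')$ over $A\to A'$. Let $\cA_i$ be the set of
axes of type $i$ with successor $A'$. For $A\in\cA_i$, formula \eqref{eq:successor} gives
$t_{A'}(e_A)=u_A+O(1)\asymp n_i$, and this number lies in $(n_k/2,2n_k)$ only if $i=k$. Hence
$$
K(e_A,A')\lesssim\eta\,n_i^{-\delta}\big(1+H(A')\mathbf 1_{i=k}\big).
$$
By (G4), at most one member of $\cA_i$ is central, and it has $H(A)\le n_i^\delta$. The other
members have $H(A)=n_i/(2+2|u_A-n_i|)$. By (G4) again, these values add up to $O(n_i\log n_i)$.
Consequently
\begin{multline}\label{eq:typed}
\sum_{A\in\cA_i}(Q(A)-1)K(e_A,A')\\
\lesssim\eta\,i^{-2}\big(1+n_i^{-\eps}\log n_i\big)\big(1+H(A')\mathbf 1_{i=k}\big).
\end{multline}
If the central member is left out, then the factor $1+n_i^{-\eps}\log n_i$ may be replaced by
$n_i^{-\eps}\log n_i$.

We have $n_k^{-\eps}\le4^{-\eps k}\lesssim k^{-2}$, and $l\le3k$ when $A'$ has type $l$. So
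\eqref{eq:generic} and \eqref{eq:typed} give $T(A')\lesssim\eta\,Q(A')$. We now fix $N$ so large
that $T(A')\le Q(A')$ for all $\xi$ and $A'$. By induction on $r$, the chains with at most $r$
axes which end at $A'$ have total weight at most $T(A')\le Q(A')$. This proves the first claim.

In view of the first claim, the total weight in the second is at most $T(A')$ with the term of
the central member of $\cA_k$ removed. The required bound again follows from \eqref{eq:generic}
and \eqref{eq:typed}.
\end{proof}

From now on constants may depend on $N$. We turn to the set $Z$. Since $N$ is large, the maps
$hf^n$, $n\ge N$, contract $I$ onto pairwise disjoint subintervals of $I$. Consider an infinite
path $k_0=1,k_1,k_2,\dots$ in the binary tree, so that $k_{j+1}^*=k_j$. Put
$$
m_j=n_{k_j},\qquad g_j=hf^{m_1}hf^{m_2}\cdots hf^{m_j},\qquad g_0=\mathrm{id},
$$
and let $\xi$ be the point of $\bigcap_jg_jI$. As the path varies, these points form a Cantor
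set $Z_0$.

There is a Cantor set $Z\subset Z_0$ with $\gamma Z\cap Z=\emptyset$ for all
$\gamma\ne\mathrm{id}$. Indeed, suppose that $2^{j-1}$ disjoint non-empty clopen subsets of $Z_0$
have been chosen. They are uncountable, so we can pick two points in each, all with trivial
stabilizers and on distinct orbits. Surround these $2^j$ points by small disjoint clopen sets,
contained in the previous ones, whose union is disjoint from its images under the first $j$
non-trivial elements of $\Gamma$. The intersection of these unions is $Z$. No point of $Z$ is an
endpoint of an axis.

\begin{lem}\label{lem:series}
$P(\xi)<\infty$ for every $\xi\in Z$.
\end{lem}

\begin{proof}
Let $E_j=g_jA_0$. Since $g_j^{-1}\xi\in hf^{m_{j+1}}I$, we have
$$
|u_{E_j}-m_{j+1}|\le\tfrac14,\qquad E_j^\sharp=E_{j+1}.
$$
Thus $E_j$ is central of type $k_{j+1}$, and $H(E_j)\asymp m_{j+1}^\delta$. By
\eqref{eq:successor}, $t_{E_j}(e_{E_{j-1}})=m_j+O(1)$. At this point $\Theta_{k_j}$ takes the
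value $6\log m_j\ge\beta_{k_{j+1}}(u_{E_j})$. Lemma~\ref{lem:lower} therefore gives
$$
\exp c_\xi(e_{E_{j-1}},e_{E_j})\gtrsim m_j^{-\delta}m_{j+1}^\delta .
$$
In terms of $y_j=m_{j+1}^\delta\exp c_\xi(e_{E_j},o)$ this says that $y_j\lesssim y_{j-1}$. So
$y_j$ grows at most exponentially.

Let $p\in\Gamma o$. By \eqref{eq:successor} and the inequality $m_j\ge m_{j-1}^2$, we have
$d(p,e_{E_{j-1}})/m_j\to0$. Hence $t_{E_j}(p)>N$ for large $j$, by (G1). Stop the chain of
Lemma~\ref{lem:upper} at the first axis which belongs to $\{E_0,E_1,\dots\}$, say at $E_j$. Then
$e^{c_\xi(p,o)}$ is at most the weight of this chain multiplied by $m_{j+1}^{-\delta}y_j$.

If $j\ge1$, the chain does not arrive from $E_{j-1}$. By (G4), $E_{j-1}$ is the only central axis
of type $k_j$ with successor $E_j$. Summing over $p$, and using the two parts of
Lemma~\ref{lem:chains} for $j=0$ and $j\ge1$ respectively, we get
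$$
P(\xi)\lesssim y_0+\sum_{j\ge1}y_j\big(m_{j+1}^{-\delta}+m_j^{-\eps}\log m_j\big).
$$
This is finite because $m_j\ge(4N)^{2^j}$.
\end{proof}

\subsection{H\"older continuity with respect to a density}

Let $(\nu_p)$ be any density for $c$. In this subsection constants may also depend on the
density. Write $\angle_p(J)$ for the visual angle of an open arc $J$ seen from $p$. We claim that
\begin{equation}\label{eq:shadow}
\nu_p(J)\gtrsim\angle_p(J)^\delta .
\end{equation}
When $\angle_p(J)\ge1$, this follows from full support and cocompactness. Otherwise let $q$ be
the projection of $p$ onto the geodesic joining the endpoints of $J$. Then $\angle_q(J)\ge1$ and
$e^{-d(p,q)}\asymp\angle_p(J)$. Every ray from $p$ to $J$ passes at bounded distance from $q$,
so the first part of Lemma~\ref{lem:lower} gives \eqref{eq:shadow}.

We first treat a single axis. For $a\in\R$ let $p_a$ be the point of $A_0$ with $\tau(p_a)=a$,
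and let $S_a=\{\xi\in\partial\HH:\tau(\xi)>a+N\}$.

\begin{lem}\label{lem:local}
For every $a\in\R$ and every open arc $J$ with endpoints $\xi,\xi'$,
$$
|\Phi_a(\xi)-\Phi_a(\xi')|\lesssim\nu_{p_a}(J\cap S_a)^\alpha .
$$
\end{lem}

\begin{proof}
Write $\nu=\nu_{p_a}$, and regard $t=\tau-a$ and $u$ as functions on $S_a\setminus\{0\}$. The
function $\Phi_a$ is continuous and vanishes off $S_a$. By cutting $J$ at $0$ and at the
endpoints of $S_a$, and passing to a limit, we may assume that
$\overline J\subset S_a\setminus\{0\}$.

Suppose that $t$ runs through $(t_0,t_0+r)$ on an arc $J'\subset S_a\setminus\{0\}$. If $r\le1$,
then $J'$ is seen from $p_{a+t_0}$ at an angle $\asymp r$. So Lemma~\ref{lem:lower} and
\eqref{eq:shadow} give $\nu(J')\gtrsim t_0^{-\delta}r^\delta$. Adding such estimates, we obtain
for $r\le t_0$
\begin{equation}\label{eq:tmass}
\nu(J')\gtrsim t_0^{-\delta}\min(r,r^\delta)\ge(r/t_0)^\delta\,t_0^{-\eps}.
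\end{equation}

The first term of \eqref{eq:phi} has derivative $O(t^{-2})$. If $t$ runs through $(t_0,t_1)$ on
$J$, then this term changes by $O(r/t_0^2)$, where $r=\min(t_1-t_0,t_0)$. As $\alpha\delta<1$,
the change is $O(\nu(J)^\alpha)$ by \eqref{eq:tmass}.

The sum in \eqref{eq:phi} vanishes outside the components of the sets $\{|u-n_l|<n_l/2\}$, which
are disjoint open arcs. So it suffices to bound its change when $J$ lies in one such component
$U$. Let $k=l^*$. On $U$ the sum is
$$
\Theta_k'(t)\chi(y),\qquad\text{where }y=\beta_l(u)-\Theta_k(t).
$$
The arc $U$ is parametrized by $u$, through $u\mapsto f^mh(\pm e^{-Lu})$ for a fixed $m$ and a
fixed sign. Since $\tau\circ h$ is smooth near $0$, we have $|dt/du|\lesssim e^{-Lu}$. In
particular $t$ and $\Theta_k(t)$ vary by $O(1)$ on $U$. We may assume that $t\asymp n_k$ on $U$,
since otherwise $\Theta_k'(t)$ vanishes there.

If $t$ changes by $r$ across $J$, then $\Theta_k'(t)$ changes by $O(rn_k^{-2}\log n_k)$. This is
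$O(\nu(J)^\alpha)$ by \eqref{eq:tmass}. It remains to prove that
\begin{equation}\label{eq:goal}
\frac{\log n_k}{n_k}\,\Delta\lesssim\nu(J)^\alpha,\qquad
\text{where }\Delta=|\chi(y(\xi))-\chi(y(\xi'))| .
\end{equation}

Assume that $\Delta>0$. Choose a subarc $J'\subset J$ on which $0\le y\le1$ and across which $y$
changes by $\Delta$. Let $s$ be its length in the parameter $u$, and let $M$ be the infimum of
$e^{\Theta_k(t)}$ on $U$. On $J'$ we have $B(t,u)\ge M$ and $e^{\beta_l(u)}\asymp M$. From the
definition of $\beta_l$, almost everywhere on $J'$,
$$
\Big|\frac{dy}{du}\Big|\lesssim\frac{\log n_l}{1+|u-n_l|}
\lesssim(\log n_l)\min\Big(1,\frac M{n_l}\Big).
$$
Therefore
\begin{equation}\label{eq:length}
s\gtrsim\frac{\Delta}{\log n_l}\qquad\text{and}\qquad Ms\gtrsim\frac{n_l\Delta}{\log n_l}.
\end{equation}

The axis $A_0$ has the same successor $A'=f^mhA_0$ relative to every $\zeta\in J'$. We apply
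Lemma~\ref{lem:lower} to $A_0$ and then, using \eqref{eq:successor}, to $A'$. This gives
$$
\exp c_\zeta(p_a,\pr_{A'}\zeta)\gtrsim n_k^{-\delta}M\,n_l^{-\delta}.
$$
A piece of $J'$ of $u$-length $s'\le1$ is seen at an angle $\asymp s'$ from the projection to
$A'$ of any of its points. Adding the estimates \eqref{eq:shadow} for such pieces, and then using
\eqref{eq:length} and $n_l\le n_k^3$, we find
\begin{align*}
\nu(J)&\gtrsim n_k^{-\delta}n_l^{-\delta}\,Ms\min(1,s^\eps)\\
&\gtrsim n_k^{-\delta}n_l^{-\eps}\Big(\frac\Delta{\log n_l}\Big)^{\delta}
\gtrsim n_k^{-1-5\eps}\Delta^\delta .
\end{align*}
Since $\Delta\le1$ and $\alpha(1+5\eps)<1$, this implies \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cocycle}]
By Lemma~\ref{lem:series}, only \eqref{eq:holder} remains to be proved. Let $d(p,q)\le1$. The
Busemann term in \eqref{eq:cocycle} changes by $O(\angle_p(J))$ across $J$, and this is
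$O(\nu_p(J)^\alpha)$ by \eqref{eq:shadow}.

Now consider the term of $A=gA_0$, and let $d=d(p,A)$. The interval of integration has length
$O(e^{-d})$. For $a$ in this interval, $gp_a$ is within distance 1 of $\pr_Ap$, and
$t_A(p,\zeta)\ge1$ for all $\zeta\in gS_a$. By (G2), the ray from $p$ to such a $\zeta$ passes at
bounded distance from $gp_a$. The first part of Lemma~\ref{lem:lower} then gives
$$
\nu_{gp_a}(J\cap gS_a)\lesssim e^{\delta d}\nu_p(J).
$$
By Lemma~\ref{lem:local} applied to $g^{-1}J$, the term of $A$ changes by
$O\big(e^{-(1-\alpha\delta)d}\nu_p(J)^\alpha\big)$ across $J$. Only axes with $t_A(p,\xi)\ge1$ or
$t_A(p,\xi')\ge1$ contribute. Since $\alpha\delta<1$, we can sum over them using \eqref{eq:count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $c$ and $Z$ from Theorem~\ref{thm:cocycle}, and let $\mathcal D_\xi$ be the unit mass at
$\xi$. Define
$$
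\nu_p=\int_Z\frac1{P(\xi)}\sum_{\gamma\in\Gamma}
e^{c_\xi(\gamma^{-1}p,o)}\,\mathcal D_{\gamma\xi}\ d\mu(\xi).
$$
Reindexing the sum shows that $\gamma_*\nu_p=\nu_{\gamma p}$. The identity
$$
c_\xi(\gamma^{-1}p,o)-c_\xi(\gamma^{-1}q,o)=c_{\gamma\xi}(p,q)
$$
shows that $d\nu_p/d\nu_q=e^{c(p,q)}$. Since the translates of $Z$ are disjoint,
$\nu_o(\Gamma E)=\mu(E)$ for Borel sets $E\subset Z$. Thus $(\nu_p)$ is a density and $\nu_o$ is
a probability measure. Lemma~\ref{lem:coordinates} provides the action.
\end{proof}

\section{Application to the ergodicity problem}

We now deduce Theorem~\ref{thm:counter}. After that we prove Theorem~\ref{thm:modulus}, where
there is no surface relation to respect and the distortion can be built directly into a
generator.

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Apply Theorem~\ref{thm:main} to a measure $\mu$ without atoms. Every fibre of $\pi$ then has
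length zero, so $\pi$ is a homeomorphism. The translates of the Cantor set $\pi^{-1}(Z)$ are
pairwise disjoint, and their union has full measure. If $\mu(E)=\frac12$, then
$\pi^{-1}(\Gamma E)$ is an invariant set of measure $\frac12$. This proves (1).

For (2), let $\mu$ have infinitely many atoms, of total mass $\frac12$. The fibres of $\pi$ with
positive length are those over the orbits of these atoms. Let $\Lambda$ be the complement of the
union of their interiors. It is closed and invariant, and has measure $\frac12$. Any non-empty
closed invariant set is mapped by $\pi$ onto $\partial\HH$. It therefore contains all one-point
fibres, and these are dense in $\Lambda$. Hence $\Lambda$ is the unique minimal set. Being neither
finite nor the whole circle, it is exceptional. Distinct atoms of $\mu$ lie on distinct orbits and
have trivial stabilizers, so the same is true of the corresponding gaps.
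\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:modulus}]
Let $R(x)=x+\frac12$ and $D=[\frac14,\frac34)$, so that $R$ exchanges $D$ with its complement. Let
$Y=[-\sigma,\sigma]$, where we take $\sigma=0$ for (A) and $\sigma=\frac18$ for (B).

\emph{The generator.} For $k\ge1$ let $W_k=\sigma+4^{-k-2}[1,2]$, and let $M_k$ be the closed
middle third of $W_k$. We make the following choices.
\begin{itemize}
\item A smooth function $\theta_k\colon W_k\to[0,1]$ which equals 1 on $M_k$ and vanishes near the
endpoints of $W_k$.
\item A closed interval $D_k\subset\interior D$ with $|D_k|\ge(1-4^{-k})|D|$.
\item A smooth path $h_k^s$, $0\le s\le1$, of diffeomorphisms of $D$ supported in a common compact
subset of $\interior D$, such that $h_k^0=\mathrm{id}$ and $h_k^1$ maps $D_k$ affinely onto
$R(M_{2k})$.
\end{itemize}
After that we choose small numbers $\lambda_k>0$. Every condition that we impose on $\lambda_k$
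holds once it is small enough in terms of the data above.

If the $\lambda_k$ decrease fast enough, there is a $C^\infty$ vector field $X\ge0$ on $\T$ which
vanishes exactly on $Y$, equals $\frac12$ on $\overline D$, is less than $\frac12$ elsewhere, and
equals $\lambda_k$ on $W_k$. Let $a$ be its time-one map. Then $a(\frac14)=\frac34$, so the
intervals $I_n=a^{-n}D$, $n\in\Z$, partition $\T\setminus Y$. On $I_n$ we have $(a^n)'=1/(2X)$.
Let $x_n$ be the left endpoint of $I_n$. Put $g_n=h_k^{\theta_k(x_n)}$ if $x_n\in W_k$, and
$g_n=\mathrm{id}$ if $x_n$ lies in no $W_k$. Define
$$
\tilde a=a^{1-n}g_{n-1}^{-1}g_na^n\ \text{ on }I_n,\qquad \tilde a=\mathrm{id}\ \text{ on }Y.
$$
Then $\tilde a$ agrees with $a$ near every $x_n$, and $\tilde a^n=g_na^n$ on $I_n$.

For small $\lambda_k$, the difference $\psi=\tilde a-a$ is non-zero only on intervals $I_n$ for
which $I_n\cup I_{n-1}$ lies in some $W_k$. There $a^n|_{I_n}$ and $a^{n-1}|_{I_{n-1}}$ are affine
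with slope $1/(2\lambda_k)$. Also $g_{n-1}^{-1}g_n$ is $O(\lambda_k)$-close to the identity in
$C^2$, because $x_{n-1}-x_n=\lambda_k$. So on $W_k$ we have
$$
|\psi'|\le C_k\lambda_k,\qquad|\psi''|\le C_k,
$$
where $C_k$ depends only on $\theta_k$ and the path $h_k^s$. By concavity of $\omega$, for
$x,y\in W_k$,
$$
|\psi'(x)-\psi'(y)|\le2C_k\min(\lambda_k,|x-y|)
\le\frac{2C_k\lambda_k}{\omega(\lambda_k)}\,\omega(|x-y|).
$$
We require $2C_k\lambda_k\le\min(\omega(\lambda_k),16^{-k})$, which is possible because
$\omega(t)/t\to\infty$. Since $\psi$ vanishes near the endpoints of each $W_k$, the diffeomorphism
$\tilde a$ is $C^{1+\omega}$. It is $C^\infty$ away from $\sigma$. It is twice differentiable at
$\sigma$, since $\psi'(x)=O(|x-\sigma|^2)$.

Let $G=\langle\tilde a,R\rangle$. Any $\tilde a$-invariant probability measure is carried by $Y$,
and $R(Y)\cap Y=\emptyset$. So $G$ has no invariant probability measure.

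\emph{The minimal set.} Define $F\colon\T\setminus Y\to\T\setminus D$ by $F=R\tilde a^n$ on $I_n$.
Thus $F=R$ on $D$. We require $(h_k^s)'>2\lambda_k$ for all $s$, and then $F'>1$ outside
$\overline D\cup Y$.

Let $\Sigma$ be a non-empty closed $G$-invariant set. It meets $D$. The map $R\tilde a$ sends
$\overline D$ into itself, fixes $\frac14$, and has derivative less than 1 on
$(\frac14,\frac34]$. Hence $\Sigma$ contains $\frac14$, and with it all the points $x_n$ and
$\pm\sigma$. Consequently a component $J$ of $\T\setminus\Sigma$ lies either in $\interior Y$ or in
the interior of some $I_n$. In the latter case $F(J)$ is again a component. If all iterates
$F^j(J)$ were defined, their lengths would increase strictly at least at every second step. We
would then have infinitely many components of length at least $|J|$, which is impossible. So some
iterate lies in $\interior Y$. This shows that every such $\Sigma$ contains the closed invariant set
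$$
\Lambda=\T\setminus G(\interior Y).
$$
In particular, $G$ is minimal when $\sigma=0$.

\emph{Invariant sets of positive measure.} Let
$$
\Omega_k=\{x:\ F^j(x)\in M_{2^jk}\text{ for all }j\ge0\}.
$$
We require $2\lambda_k\le4^{-k}|M_k|$. Then the intervals $I_n\subset M_k$ fill a proportion at
least $1-4^{-k}$ of $M_k$. Each of them has a subinterval of relative length at least $1-4^{-k}$
which $F$ maps affinely onto $M_{2k}$. By induction on the number of iterates,
$$
\Leb(\Omega_k)\ge|M_k|\prod_{j\ge0}\big(1-4^{-2^jk}\big)^2>0.
$$

We have $F\circ\tilde a=F$, and for every $x$ either $F(x)=R(x)$ or $F(R(x))=x$. So if the forward
$F$-orbit of $x$ is defined for all time, then so is that of $g(x)$ for each $g\in G$, and the two
orbits have a common tail. It follows that the invariant sets $G\Omega_k$, for odd $k$, are
pairwise disjoint and are contained in $\Lambda$. When $\sigma=0$, the group $G$ is therefore
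minimal and not ergodic. When $\sigma=\frac18$, the set $\Lambda$ is a minimal set of positive
measure which is not the whole circle, so it is an exceptional minimal set violating (B).
\end{proof}

\end{document}
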